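\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newcommand{\Ho}{\mathbb{H}^{3}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{{\bf M}^{3}}
\newcommand{\wt}{\widetilde}
\newcommand{\cc}{{\bf c}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\inte}{\operatorname{int}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\begin{document}

\title[The growth constant]{The growth constant for essential surfaces in a closed hyperbolic three manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the fundamental group of a closed hyperbolic three manifold has $((c+o(1))g)^{2g}$ surface subgroups of genus at most $g$. The constant $c>0$ is the same for conjugacy classes and for commensurability classes. This was conjectured by Kahn and Markovi\'c.
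\end{abstract}

\maketitle

\section{Introduction}

Throughout the paper $\M=\Ho/\Gamma$ is a closed hyperbolic 3-manifold, with $\Gamma<{\bf PSL}(2,\mathbb{C})$.

\begin{definition}
A surface subgroup of genus $g\ge2$ is a subgroup of $\Gamma$ isomorphic to the fundamental group of the closed orientable surface of genus $g$. We write $s_2(\M,g)$ for the number of conjugacy classes of such subgroups of genus at most $g$, and $s_1(\M,g)$ for the number of classes left when commensurable subgroups are also identified.
\end{definition}

Masters \cite{masters} bounded these numbers above by $g^{Cg}$. Kahn and Markovi\'c proved that surface subgroups exist \cite{km-1}, and then in \cite{km-2} that
\begin{equation}\label{km}
(c_1g)^{2g}\le s_1(\M,g)\le s_2(\M,g)\le(c_2g)^{2g}
\end{equation}
for large $g$ and two constants $c_1,c_2>0$. They conjectured that $c_1$ and $c_2$ can be taken arbitrarily close to each other \cite[Conjecture 1.1]{km-2}. We prove this conjecture.

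\begin{theorem}\label{thm-main}
For every closed hyperbolic 3-manifold $\M$ there is a constant $0<c(\M)<\infty$ such that
$$
\lim_{g\to\infty}\frac1g\sqrt[2g]{s_1(\M,g)}=\lim_{g\to\infty}\frac1g\sqrt[2g]{s_2(\M,g)}=c(\M).
$$
Both limits are unchanged if only quasifuchsian subgroups are counted.
\end{theorem}

Since \cite{km-2}, nearly Fuchsian subgroups have been counted by Calegari, Marques and Neves \cite{cmn} and by Kahn, Markovi\'c and Smilga \cite{kms}. Han, Rao and Wan \cite{hrw} extended (\ref{km}) to quasifuchsian subgroups of cusped manifolds, and they list the conjecture among the open problems. As far as we know, all earlier bounds for $s_i(\M,g)$ leave a gap that is exponential in $g$.

We do not compute $c(\M)$. We show that a large supply of surfaces in one genus yields a comparable supply in all much larger genera. In Section 3 we cut a typical surface along a sparse graph, so that the injectivity of what is left can be checked locally. In Section 4 we mix the cut surfaces with one another, and close up the results at a small cost.

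Several tools are borrowed. Ribbon graphs are counted by the spanning tree argument of \cite{km-2}. The mixing uses the configuration model of Bordenave and Caputo \cite{bc}; a similar count underlies Bowen's $f$-invariant \cite{bowen}. The closing construction is a topological version of the hamster wheels of Kahn and Wright \cite{kw}. It also uses Klein--Maskit combination \cite{maskit} in the virtual form found in \cite{gitik,baker-cooper}, and it finds closed surfaces on the boundary of an amalgam, as in \cite{cf}.

Theorem \ref{thm-main} shows that finite covers and virtual fibers do not raise the growth constant.

\begin{corollary}
The number $s_2(\M,g)$ is at most $e^{o(g)}$ times the number of commensurability classes of quasifuchsian surface subgroups of genus at most $g$.
\end{corollary}

\section{Projective surfaces with holonomy in $\Gamma$}

\subsection{Notation and known results}
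Let $\wt s(n)$ be the number of conjugacy classes of surface subgroups with $2g-2=n$, and set
$$
\cc=\limsup_{n\to\infty}\frac1n\sqrt[n]{\wt s(n)}.
$$
By (\ref{km}) we have $0<\cc<\infty$. We will show that $c(\M)=2\cc$.

Fix $o\in\Ho$ and write $d(u,v)=d(uo,vo)$ for $u,v\in\Gamma$. The limit set and the domain of discontinuity of $H<\Gamma$ are $\Lambda(H),\Omega(H)\subset S^2$. The letter $C$ denotes varying constants that depend only on $\M$ and on choices made once for $\M$, while $C(t)$ may also depend on $t$. The genus of a disconnected surface is the sum of the genera of its components. A subsurface is essential if its boundary curves are homotopically non-trivial. A union of triangles is regarded as a subsurface after separating it at its pinch points.

We use the following results.

\begin{itemize}
\item[(K1)] Any two disjoint round circles in $S^2$ are separated by the limit set of a quasifuchsian surface subgroup of $\Gamma$ (\cite{km-1}; see \cite[Theorem 1.1]{cf}).
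\item[(K2)] A finitely generated $H<\Gamma$ with $\Omega(H)\neq\emptyset$ is convex cocompact \cite{agol-1,cg,canary}. If $H_1,H_2$ are convex cocompact then so is $H_1\cap H_2$, and its limit set is $\Lambda(H_1)\cap\Lambda(H_2)$ \cite{ss}.
\item[(K3)] Every finitely generated subgroup of $\Gamma$ is an intersection of finite index subgroups \cite{agol-2}.
\item[(K4)] If $G$ is a surface subgroup, then $\Ho/G$ is homeomorphic to $S\times\R$, where $S=S\times\{0\}$ is an embedded minimal surface with curvature in $[-C,-1]$ \cite{bonahon,sy,fhs,schoen}.
\item[(K5)] Given $C_0,\kappa,L_0>0$ there is $L_1$ with the following property. If points $x_i\in\Ho$ satisfy $d(x_i,x_{i+1})\le C_0$, and $d(x_i,x_j)\ge\kappa|i-j|$ for $L_0\le|i-j|\le L_1$, then $|i-j|\le L_1(d(x_i,x_j)+1)$ for all $i,j$ \cite[Chapter 3]{cdp}.
\end{itemize}

\subsection{Univalent surfaces}
A \emph{$\Gamma$-surface} is a compact surface, possibly disconnected or with boundary, with charts into $S^2$ whose transition maps lie in $\Gamma$. Arcs drawn on it are piecewise circular. It is \emph{univalent} if the developing map is injective on the universal cover of each component. We then identify that cover with its image.

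By (K2), the closed connected univalent surfaces with $\chi<0$ are the quotients $\Omega/G$, where $G<\Gamma$ is a quasifuchsian surface subgroup and $\Omega$ is a component of $\Omega(G)$. Their isomorphism classes correspond to conjugacy classes of pairs $(G,\Omega)$.

A \emph{flap} of a univalent surface is a closed disc whose frontier is one arc, or an essential closed annulus whose frontier is one curve. Two flaps are \emph{complementary} if, for given choices of developing maps, they have lifts with the same stabilizer $I$, the same frontier, disjoint interiors, and union $\Omega(I)$.

\begin{lemma}\label{lemma-glue}
Suppose that a family of disjoint flaps of a univalent surface is divided into complementary pairs. Delete the flaps and glue their frontiers in pairs. The resulting $\Gamma$-surface is univalent.
\end{lemma}

\begin{proof}
The universal cover of a new component is a tree of old universal covers $X_i\subset S^2$ with their flaps removed. Suppose $X_i$ and $X_j$ are adjacent across flaps $D\subset X_i$ and $D'\subset X_j$. The group $I$ acts freely on $X_j$, so $X_j\subset\Omega(I)$ and $X_j\setminus D'\subset\inte D$. In particular, the other flaps of $X_j$ lie in $\inte D$. By induction, everything beyond the frontier of $D$ develops into $\inte D$, which misses what is left of $X_i$.
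\end{proof}

\subsection{Standard triangulations}
Let $\beta_\xi$ be the Busemann function that decreases towards $\xi\in S^2$. Let $Y\subset\Ho$ be closed and convex. If $\xi$ is not in the closure of $Y$, then $\beta_\xi$ has a unique minimum $\pi_Y(\xi)$ on $Y$. The angle at that point between $\xi$ and any $y\in Y$ is at least $\pi/2$, so
\begin{equation}\label{busemann}
\beta_\xi(y)\ge\beta_\xi(\pi_Y(\xi))+d(y,\pi_Y(\xi))-1,\qquad y\in Y.
\end{equation}

Call $V\subset\Gamma$ $K$-quasiconvex if every geodesic segment with ends in $Vo$ stays within $K$ of $Vo$. The \emph{cell} of $v\in V$ is
$$
P_v=\{\xi\in S^2:\ \beta_\xi(vo)\le\beta_\xi(uo)\text{ for all }u\in V\}.
$$

\begin{lemma}\label{lemma-cells}
If $V$ is $K$-quasiconvex, the cells have disjoint interiors and form a locally finite cover of the complement of the limit set of $Vo$. Only elements $u$ with $d(u,v)\le2K+4$ are needed to define $P_v$, and only for these can $P_u$ meet $P_v$.
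\end{lemma}

\begin{proof}
Suppose $\beta_\xi(uo)\le\beta_\xi(vo)$ and $d(u,v)>2K+4$. Along the first $K+2$ units of $[vo,uo]$ the function $\beta_\xi$ drops by at least $K+1$. So some $u'\in V$ with $d(u',v)\le2K+2$ has $\beta_\xi(u'o)<\beta_\xi(vo)$. This proves the second assertion. For the first, $\beta_\xi$ is unbounded below on $Vo$ when $\xi$ is a limit point. Otherwise it tends to $+\infty$ along $Vo$, locally uniformly in $\xi$.
\end{proof}

The \emph{$r$-pattern} of $V$ at $v$ is the set $\{v^{-1}u:u\in V,\ d(u,v)\le r\}$. A construction is \emph{local} if it is $\Gamma$-equivariant and its outcome near $P_v$ is determined by $v$ and the $r$-pattern at $v$, with $r=r(K)$. There are finitely many $r$-patterns. Also, $\Gamma$ is torsion free, so it acts freely on its non-empty finite subsets. Hence arbitrary choices can be made locally, by making them once for each configuration.

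Each $P_v$ is a finite intersection of round discs. Choose locally a finite graph in $P_v$ that contains its frontier and cuts its interior into discs. The union of these graphs is a cellulation, which we subdivide locally into a triangulation. If a face lies in $P_v$, we call $v$ its \emph{owner}.

For $Y$ closed and convex, apply this to $V=\{v:d(vo,Y)\le\operatorname{diam}\M\}$, which is $C$-quasiconvex. We get the \emph{standard triangulation} associated with $Y$. Over all $Y$ there are finitely many vertex stars up to $\Gamma$, and each $v$ owns at most $C$ triangles. By (\ref{busemann}),
\begin{equation}\label{owner}
d(vo,\pi_Y(\xi))\le C\qquad\text{for }\xi\in P_v.
\end{equation}
The standard triangulation of $\Omega(H)/H$ is the one associated with the convex hull of $\Lambda(H)$.

\subsection{Chains and pieces}\label{sec-pieces}
Fix an integer $n_0$, to be specified in Section \ref{sec-end} in terms of (\ref{km}) alone. Consider the limit sets of all quasifuchsian surface subgroups with $2g-2<n_0$. They form finitely many $\Gamma$-orbits of Jordan curves, and only finitely many of them exceed any given diameter. So there are two disjoint closed round discs such that none of these curves meets both. Let $J$ be one of the discs, and let $\gamma_0\in\Gamma$ map $J$ into the other. Fix disjoint closed arcs $e_-,e_+\subset\partial J$.

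A \emph{link type} is a pair $\tau=(\gamma_\tau,L_\tau)$. Here $\gamma_\tau\in\Gamma$ moves $J$ off itself, and $L_\tau\subset S^2$ is a closed topological rectangle that meets $J\cup\gamma_\tau J$ exactly in two opposite sides, $e_+$ and $\gamma_\tau e_-$. Fix a link type $\tau_0$ with $\gamma_{\tau_0}=\gamma_0$.

A \emph{chain} is an annulus in a $\Gamma$-surface that is divided into copies of $J$, called joints, alternating with copies of rectangles $L_\tau$, called links. A link of type $\tau$ and its two joints develop to $J\cup L_\tau\cup\gamma_\tau J$. We require every joint to touch a link of type $\tau_0$. The \emph{kind} of a joint is the ordered pair of types of its two links.

\begin{lemma}\label{lemma-chain}
There is a finite set $\Lc$ of link types with the following property. Let $X$ be a compact union of standard triangles of some $\Omega(H)/H$, cut along some edges. Then the interior of a collar of $\partial X$ contains one chain parallel to each boundary curve, with two joints for each boundary edge and all link types in $\Lc$.
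\end{lemma}

\begin{proof}
There are finitely many vertex stars up to $\Gamma$. So a collar can be divided into rectangles, one for each boundary edge, taken from a fixed finite list up to $\Gamma$. Choose equivariantly a subarc in the interior of each dividing side. Every open set contains a $\Gamma$-translate of $J\cup L_{\tau_0}\cup\gamma_0J$. Put one in each rectangle of the list, and connect its ends to the two chosen subarcs by disjoint bands. Two bands from adjacent rectangles form a link.
\end{proof}

\begin{definition}
A piece is a univalent surface $A$ without closed components, together with a collar of $\partial A$ made of disjoint chains with link types in $\Lc$. The rest of $A$ lies to the left of the chains. For each component, with universal cover $U$ and holonomy group $H$, we require $U\subset\Omega(H)$.
\end{definition}

Isomorphisms of pieces preserve joints, links and types. The \emph{weight} of a set $\Pc$ of isomorphism classes is $w(\Pc)=\sum_{A\in\Pc}1/|\Aut A|$.

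A connected piece $A$ lies in the boundary of the compact irreducible manifold $(\Ho\cup\Omega(H))/H$, and the inclusion is an isomorphism on $\pi_1$. This manifold is therefore $A\times[0,1]$ \cite[Chapter 10]{hempel}. The \emph{mirror} $A^*$ is the union of $(\Omega(H)/H)\setminus A$ and the chains of $A$. It is univalent, it is homeomorphic to $A$, and it determines $A$. The rest of $A^*$ lies to the right of the chains. We take mirrors of disconnected pieces componentwise.

For a component of a piece, let $V\subset\Gamma$ be the set of charts $v:J\to U$ of the joints in $U$. For $v\in V$, let $U_v$ be the union of $P_v\cap U$, the joint $vJ$, and the link that follows it.

\begin{definition}
A piece is $K$-tame if the following hold for each component.
\begin{enumerate}
\item The set $V$ is $K$-quasiconvex.
\item For $u,v\in V$, every point of $U_u$ can be joined to every point of $U_v$ by a path in $U$ that meets only cells $P_{v'}$ with $d(v',v)\le K(d(u,v)+1)$.
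\end{enumerate}
\end{definition}

\section{The upper bound}

In this section we bound $\wt s(n)$ by the weight of a set of tame pieces with short boundary. Throughout, $G=\pi_1(S)<\Gamma$ is a surface subgroup of genus $g$, and $n=2g-2$.

\begin{theorem}\label{thm-upper}
For every $\delta>0$ there is $K$ such that the following holds for all large $n$. There are integers $n',m$ with $0\le n-n'\le\delta n$ and $m\le\delta n$, and a finite set $\Pc$ of $K$-tame pieces with $-\chi=n'$ and $m$ joints, such that
$$
\wt s(n)\le(\delta n)^n+e^{\delta n}n^{n-n'}w(\Pc).
$$
\end{theorem}

\subsection{Ribbon graphs and short curves}
Fix a word metric on $\Gamma$. For each connected ribbon graph, fix an ordering of its faces and a base corner in each face. A \emph{code of size $\nu$} is such a graph with at most $\nu$ edges, with elements of $\Gamma$ of total word length at most $\nu$ attached to its edges and faces.

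\begin{lemma}\label{lemma-code}
\begin{enumerate}
\item There are at most $C^\nu\nu^{2h}$ codes of size $\nu$ and genus $h$.
\item Let $B\subset S$ be a connected essential subsurface with non-empty boundary and $|\chi(B)|\le\nu$. Suppose its boundary curves represent the conjugacy classes of elements $c_i\in\Gamma$ of total word length at most $\nu$. Then there is a code of size $C\nu$ whose graph is a spine of $B$, whose edge labels give $\pi_1(B)\to\Gamma$, and whose face labels conjugate the face holonomies to the $c_i$. Each conjugator may be prescribed modulo powers of $c_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A ribbon graph of genus $h$ consists of a plane spanning tree, $2h$ further edges that make a graph with one face, and disjoint diagonals of that face. The tree and the diagonals are described by bracket words, so they have $C^\nu$ possibilities. The $2h$ edges have at most $(2\nu)^{4h}/(2h)!\le e^{2\nu}(2\nu)^{2h}$ possibilities, and the labels have $C^\nu$.

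(2) If $B$ is an annulus, use its closed geodesic as the spine. Otherwise realize $B$ as a pleated surface with geodesic boundary \cite{thurston} and add collars of width one. The result has area at most $C\nu$ and systole at least $1/C$, so it has a triangulation with $C\nu$ edges of bounded length. Collapse it to a spine, and join each vertex to the base point of $\M$ by a short path. This gives the edge labels.

Translation lengths in $\Gamma$ are bounded below, so the axis of a non-trivial element of word length $t$ passes within $Ct$ of $o$. After multiplication by a power of $c_i$, a conjugator therefore has length at most $C$ times the sum of the lengths of $c_i$ and of its face.
\end{proof}

We call $G$ \emph{$\ell$-generic} if $n\ge\ell$ and $S$ does not carry $n/\ell$ or more disjoint, pairwise non-isotopic, essential simple curves whose geodesics in $\M$ have length at most $\ell$.

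\begin{lemma}\label{lemma-generic}
Fix $\ell$ and $\delta>0$. For large $n$, at most $(\delta n)^n$ conjugacy classes are not $\ell$-generic.
\end{lemma}

\begin{proof}
Take $k\ge n/\ell$ such curves. We first find $k'\ge k/10$ disjoint curves of length at most $C(\ell)$ with connected complement. If the dual graph has first Betti number at least $k/10$, take the curves outside a spanning tree. Otherwise the graph has more than $9k/10$ vertices, and at most $2k/3$ of them have valence three or more. So more than $k/5$ complementary components have positive genus. Half of these have $|\chi|\le10\ell$. By Lemma \ref{lemma-code}(2), each of those contains a non-separating simple curve of length at most $C(\ell)$.

The class of $G$ is determined by the holonomies of the $k'$ curves, a code of size $C(\ell)n$ and genus $g-k'$ for their complement, and a pairing of its $2k'$ faces. This leaves at most $C(\ell)^nn^{2g-2k'}(2k')^{k'}$ possibilities. The sum over $k'$ is at most $C(\ell)^nn^{n-n/(10\ell)}$.
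\end{proof}

\subsection{Sparse cuts}
Let $X\subset S$ be a triangulated essential subsurface without annular components; we allow $X=S$. For the universal cover $\wt X$ of each component, suppose we have an equivariant map $\phi$ from the set of triangles of $\wt X$ to $\Ho$. We call $X$ \emph{$(\epsilon,k)$-regular} if the following hold, with fixed constants $C$ and $C(t)$.
\begin{itemize}
\item[(a)] There are at most $Cn$ triangles, the vertex degrees are at most $C$, and adjacent triangles have $\phi$-images at distance at most $C$.
\item[(b)] A disc in the interior of $\wt X$ bounded by $t$ edges has at most $C(t)$ triangles.
\item[(c)] There is a set $Z$ of at most $\epsilon n$ triangles, including all that meet $\partial X$, such that $\phi$ sends at most $k$ triangles of $\wt X$ not lying over $Z$ into any unit ball.
\end{itemize}
Paths and distances between triangles refer to the dual graph.

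\begin{lemma}\label{lemma-cut}
For every $\delta>0$ there is $\epsilon>0$, and then for every $k$ there are $L$ and $\ell$, such that the following holds. If $G$ is $\ell$-generic and $X$ is $(\epsilon,k)$-regular, there is a subgraph $\Theta\supset\partial X$ with at most $\delta n$ edges such that:
\begin{enumerate}
\item The set $\Theta\cup(S\setminus X)$ is connected and contains an essential loop. In particular, the components of $X$ cut along $\Theta$ are $\pi_1$-injective.
\item In the universal cover $U$ of such a component, every triangle is within $L$ of $\partial U$, and $d_U(\Delta,\Delta')\le L(d(\phi\Delta,\phi\Delta')+1)$ for all triangles $\Delta,\Delta'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Here $o(n)$ denotes a quantity whose ratio to $n$ tends to zero as $\ell\to\infty$, with the other parameters fixed.

\emph{Step 1.} For fixed $r$, only $o(n)$ triangles lie on essential loops of length at most $r$ that avoid $Z$. To see this, take a maximal disjoint family of simple such loops. Every triangle in question is within $r$ of the family. The family represents $o(n)$ isotopy classes in $S$, and each of these splits into at most two classes in $X$. The loops in one class have lifts invariant under one element $c$, and $c$ moves their $\phi$-images by at most $Cr$. The set of points moved this little has diameter at most $C(r)$ modulo $c$. By (c), the class contains at most $kC(r)$ loops.

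\emph{Step 2.} Choose a maximal set $\mathcal N$ of vertices at mutual distance more than $2R$ in the 1-skeleton. The balls of radius $R$ about them are disjoint. At most $C\epsilon n$ of these balls meet $Z$, and by Step 1 only $o(n)$ of the others contain an essential loop.

Each remaining ball lifts to $\wt X$. For $t\le R$, its sphere of radius $t$ contains a cycle that bounds a disc with at least $t$ triangles. By (b), the size of this sphere tends to infinity with $t$. So the ball has at least $R\psi(R)$ vertices, for a fixed function $\psi\to\infty$, and
$$
|\mathcal N|\le\frac{Cn}{R\psi(R)}+C\epsilon n+o(n).
$$
Within each component of $X$, join the points of $\mathcal N$ and all edges of triangles of $Z$ into a connected graph. This takes at most $CR(|\mathcal N|+|Z|)$ edges. If $X=S$, add at most $4R+1$ edges so that the graph contains an essential loop. Call the result $\Theta_0$. Taking $R$ large, then $\epsilon$ small, then $\ell$ large, we get at most $\delta n/2$ edges.

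\emph{Step 3.} Join the other vertices to $\Theta_0$ by a forest $\Fc$ of shortest paths. It has depth at most $2R$. Let $\Gc$ be the graph dual to the edges outside $\Theta_0\cup\Fc$. The triangles of $Z$ are isolated in $\Gc$. The preimage of $\Gc$ in $\wt X$ is a forest, because the preimage of $\Theta_0\cup\Fc$ joins every vertex to infinity.

Let $p>0$ be small. Call a reduced path of length $t$ in $\Gc$ \emph{bad} if the ends of a lift have $\phi$-images at distance less than $pt/4$. A path in a forest is determined by its ends. By (c) and the volume growth of $\Ho$, there are therefore at most $Ckn\,e^{pt/2}$ bad paths of length $t$.

Delete each edge of $\Gc$ independently with probability $p$. A path with $t$ distinct edges survives with probability at most $e^{-pt}$. Choose $L_0$ with $Ck\sum_{t\ge L_0}e^{-pt/2}\le p$. Then the expected number of surviving bad paths with distinct edges and length at least $L_0$ is at most $pn$. Delete one edge from each of them. For some outcome, at most $Cpn$ edges have been deleted in all.

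Take $L_1$ from (K5) with $\kappa=p/4$, and delete also the edges on cycles of $\Gc$ of length at most $L_1$. By Step 1 there are $o(n)$ of these. The remaining graph $\Gc'$ has no bad path with length in $[L_0,L_1]$, so (K5) applies to all of its reduced paths.

Let $\Theta$ consist of $\Theta_0$, the edges dual to the deleted ones, and the paths in $\Fc$ from their ends to $\Theta_0$. We have added at most $CRpn+o(n)$ edges, which is at most $\delta n/2$ for $p$ small and $\ell$ large. Statement (1) holds by construction. Two triangles adjacent across an edge of $\Fc\setminus\Theta$ are joined in $\Gc'$ by the path around the subtree beyond that edge. Hence the triangles of $U$ form one component of the preimage of $\Gc'$, and (2) follows.
\end{proof}

\subsection{The proof of Theorem \ref{thm-upper}}
We need a projective structure on most of $S$. It is provided by the next lemma, whose proof occupies Section \ref{sec-room}.

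\begin{lemma}\label{lemma-room}
For every $\epsilon>0$ there is $\ell$ such that the following holds if $G$ is $\ell$-generic. There is an essential subsurface $X\subset S$ of genus at least $g-\epsilon n$, without annular components. Each component is identified, compatibly with holonomy, with a union of standard triangles of $\Omega(H)/H$ for some convex cocompact $H<G$. In all, $X$ has at most $Cn$ triangles and at most $\epsilon n$ boundary edges.
\end{lemma}

\begin{remark}
If $G$ is quasifuchsian, one can take $X$ to be a component of $\Omega(G)/G$. Section \ref{sec-room} is needed only because $G$ may be a virtual fiber.
\end{remark}

Take such an $X$, and let $\phi(\Delta)=vo$, where $v$ owns $\Delta$. Then $X$ is $(C\epsilon,C)$-regular. Only (b) needs an argument. Translate the disc so that one of its boundary triangles is owned by the identity. By (\ref{owner}), its boundary is at spherical distance at least $1/C(t)$ from $\Lambda(H)$. The disc misses $\Lambda(H)$, so all of it is at least that far from $\Lambda(H)$. Since $o$ is within $C$ of the convex hull, the disc projects into a ball of radius $C(t)$ about $o$. It therefore has at most $C(t)$ triangles.

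Cut $X$ along the graph $\Theta$ of Lemma \ref{lemma-cut} and discard the disc components. Insert chains by Lemma \ref{lemma-chain} and discard the annuli outside them. The resulting surface $A\subset S$ has faithful holonomy, and each component embeds in some $\Omega(H)/H$. So $A$ is a piece. It has $m\le4\delta n$ joints. Its complement $B$ is connected and essential. If $\epsilon\le\delta$, then $n'=-\chi(A)$ satisfies $0\le n-n'\le C\delta n$.

We check that $A$ is $K$-tame with $K=C(L)$. By Lemma \ref{lemma-cut}(2), $\phi$ is a quasi-isometric embedding on each $U$, and $Vo$ is within Hausdorff distance $C(L)$ of its image. So $V$ is $C(L)$-quasiconvex. Suppose a triangle $\Delta$ of $U$ meets the cell $P_v$ of $V$ at $\xi$. The set $Vo$ lies within $C$ of the convex hull of $\Lambda(H)$, and it has a point within $C(L)$ of $\phi(\Delta)$. As $vo$ minimizes $\beta_\xi$ on $Vo$, (\ref{busemann}) and (\ref{owner}) give $d(vo,\phi\Delta)\le C(L)$. A shortest path of triangles, pushed off the discarded annuli, now gives the second condition of tameness.

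Finally we count the groups $G$ that lead to a given $A$. Let $A$ have $b$ boundary curves, so that the genus $h$ of $B$ satisfies $2h+b=n-n'+2$. The holonomy of a boundary curve, read in the chart of one of its joints, is a product of elements $\gamma_\tau$, one for each link. By Lemma \ref{lemma-code}, the class of $G$ is determined by $A$, a code of size $C\delta n$ and genus $h$, and an ordered list of joints, one on each boundary curve. The list says where the faces are attached. Changing a conjugator by a power of $c_i$ is a Dehn twist and does not change $G$.

The group $\Aut A$ acts freely on the at most $m^b$ lists, and equivalent lists give the same class. So for small $\delta$ at most
$$
C^{\delta n}n^{2h}m^b/|\Aut A|\le C^{\delta n}n^{n-n'+2}/|\Aut A|
$$
classes lead to $A$. Sum over $A$, and keep the pair $(n',m)$ that contributes most among the at most $n^2$ pairs. Lemma \ref{lemma-generic} accounts for the non-generic classes. After replacing $\delta$ by $\delta/C$, this proves Theorem \ref{thm-upper}.

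\subsection{The proof of Lemma \ref{lemma-room}}\label{sec-room}
We will cut $S$ into convex cocompact subsurfaces $Q$. The conformal boundary of each is the double of $Q$, and we will show that $\partial Q$ can be pushed off most of it.

Realize $S$ in $M_G=\Ho/G$ as in (K4). Let $\wt S\subset\Ho$ be its preimage, with intrinsic metric $d_S$. The area of $S$ is at most $2\pi n$ and its systole is at least $1/C$. So $S$ has a triangulation of bounded degree with at most $Cn$ triangles, each with diameter and side lengths at most $1$ and area at least $1/C$. For a connected subsurface of $S$ or $\wt S$, the isoperimetric inequality in curvature at most $-1$ \cite[\S2]{bz} gives
\begin{equation}\label{iso}
\text{area}\le\text{length of the boundary}+4\pi\max(0,-\chi).
\end{equation}
We also fix a triangulation of $\M$ and lift it to all covers.

\begin{lemma}\label{lemma-crowd}
For $r,\eta>0$ there is $k$ such that, for all but $\eta n$ vertices of $S$, the ball of radius $r$ in $\Ho$ about a lift contains at most $k$ vertices of $\wt S$.
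\end{lemma}

\begin{proof}
Let $Z$ be the set of exceptions, and let $Z'\subset Z$ be a maximal subset that is 1-separated in $M_G$. Counting pairs of vertices at distance at most $r$, with the first over $Z'$, gives $k|Z'|\le C(r)n$. Let $Z_t$ be the union of the triangles within $t$ steps of $Z$. For some $t\le t_0$ it has at most $Cn/t_0$ boundary edges. It lies in a subcomplex of $M_G$ with at most $C(r,t_0)n/k$ simplices. Since $H_1(S)=H_1(M_G)$, this number bounds the genus of $Z_t$. By (\ref{iso}), $|Z|\le Cn/t_0+C(r,t_0)n/k$. Take $t_0$ and then $k$ large.
\end{proof}

Thus Lemma \ref{lemma-cut} applies to $X=S$ for any $\delta$, with $\phi(\Delta)$ a point of $\Delta$. Remove a thin neighborhood of the resulting graph $\Theta$. We write $Q$ for a remaining component, $U\subset\wt S$ for a lift, and $H$ for its stabilizer. By the vertices of $U$ we mean those of the triangles that meet it. On these triangles $d_S\le L(\delta)(d+1)$, and $U$ is $C(\delta)$-quasiconvex. Volumes, genera and numbers of triangles below are summed over all $Q$.

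Enclose the unit ball about each vertex of $U$, equivariantly, in a convex polyhedron of fixed shape. Let $\widehat U$ be the union of these polyhedra, $W_U$ its closed convex hull, and $Y_U$ the closed 1-neighborhood of $W_U$.

Every $z\in Y_U$ is within $C$ of a segment with ends in $U$. By quasiconvexity we can replace these ends by points of $U$ within $C(\delta)$ of $z$, increasing the distance from $z$ to the segment by at most $1$. So there are a constant $c\ge1$, independent of $\delta$, and a number $L'(\delta)$, such that the $G$-invariant function
$$
r(z)=\inf\{d_S(x,x'):\ x,x'\in\wt S,\ d(z,[x,x'])\le c\}
$$
is at most $L'(\delta)$ on $Y_U$. Let $Y_U^+$ be the closed $c$-neighborhood of $W_U$, and let $F(z)$ be the set of all lifts $U$, of all components, with $z\in Y_U^+$.

\begin{lemma}\label{lemma-hull}
The following hold with $C$ independent of $\delta$.
\begin{enumerate}
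\item The surfaces $\partial Y_U/H$ and $\partial Y_U^+/H$ are covered by $Cn$ unit balls. Being convex, they have area at most $Cn$.
\item The integral of $|F|$ over $\{z\in M_G:|F(z)|\ge2\}$ is at most $Cn$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) It is enough to cover $\partial W_U/H$. This surface has Euler characteristic $2\chi(Q)$, and it is intrinsically hyperbolic away from the vertices of the polyhedra \cite[\S8.5]{thurston}. By Gauss--Bonnet the total area is at most $Cn$. The part within distance $1$ of $\widehat U/H$ is covered by $Cn$ balls.

Let $x\in\partial W_U$ be farther from $\widehat U$. The directions from $x$ to $\widehat U$ form a connected set whose closure lies in no open hemisphere. So $W_U$ contains a triangle with two unit sides meeting at $x$ at angle $\pi/4$. This triangle subtends a definite solid angle at some point $y$ with $d(y,x)\le2$ and $d(y,W_U)\ge1/2$. All segments from $y$ to the triangle cross $\partial W_U$. Hence $\partial W_U$ has area at least $1/C$ within distance $2$ of $x$, and (1) follows.

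(2) The boundary curves of the sets $U$ are dual to a tree. Its edge stabilizers $G_e$ are trivial or cyclic, and each edge $e$ has exactly one endpoint $U(e)$ among the sets $U$. For a finite set $F$ of these vertices, consider the subtree that it spans. Let $\mathcal E(F)$ be the set of its edges $e$ such that $U(e)$ lies in $F$ and has valence at most two in the subtree. Counting leaves gives $|F|/2\le|\mathcal E(F)|\le2|F|$ when $|F|\ge2$. Adding one element to $F$ changes $\mathcal E(F)$ by at most four edges.

Let $Z_e=\{z:e\in\mathcal E(F(z))\}$. By the last observation and (1), the perimeters of the sets $Z_e/G_e$, summed over the $G$-orbits of edges, total at most $Cn$. These sets have finite volume. In $\Ho/G_e$ the distance to the axis, or to a point if $G_e$ is trivial, has Laplacian at least $2$. So volume is at most half the perimeter. The sum of the volumes equals $\int_{M_G}|\mathcal E(F(z))|$, and (2) follows.
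\end{proof}

Write $Y=Y_U/H$. We identify $\partial Y$ with $\Omega(H)/H$ by the homeomorphism $\pi_{Y_U}$, and give it the standard triangulation associated with $Y_U$. By (\ref{owner}) and Lemma \ref{lemma-hull}, there are at most $Cn$ triangles, and their diameters are bounded by a constant $c'$. Fix a large integer $q$.

\emph{Step 1: the choice of $\delta$.} Given $T_0$, put $T_1=T_0+c+4q$ and $T_2=2T_1+c'+2$. Given $R\ge T_2$, call a vertex $x$ \emph{good} if
\begin{itemize}
\item its distance from $\Theta$ in $M_G$ exceeds $10R$, and
\item every vertex $x'$ of the same $U$ with $d(x,x')\le T_2$ has $d_S(x,x')\le R$.
\end{itemize}
We claim that $(T_0,R,\delta)$ can be chosen from a finite list depending only on $q$ so that the following hold.
\begin{itemize}
\item[(i)] The $(2T_0+c+1)$-neighborhood of $\Theta$ in $M_G$ has volume at most $n$.
\item[(ii)] At most $n/q$ triangles of $\partial Y$ come within $T_1+1$ of a vertex of $Q$ that is not good.
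\item[(iii)] The set of $z\in M_G$ with $d(z,S)\le2q$ and $T_0<r(z)\le L'(\delta)$ has volume at most $n$.
\end{itemize}

First fix $T_0$. For (ii) it suffices that all but $\eta n$ vertices be good, where $\eta=\eta(T_0,q)$. Put $R_1=T_2$. Given $R_j$, choose $\delta_j$ so small that (i) holds and at most $\eta n/3$ vertices lie within $10R_j$ of $\Theta$. This is possible by Lemma \ref{lemma-crowd} with $r=20R_j+2$. Put $R_{j+1}=R_j+L(\delta_j)(T_2+1)$.

If the second condition of goodness fails for $(R_j,\delta_j)$, then $R_j<d_S(x,x')\le R_{j+1}$ for some $x'$ with $d(x,x')\le T_2$. By Lemma \ref{lemma-crowd}, apart from $\eta n/3$ vertices, each $x$ has at most $k=k(T_2,\eta)$ such neighbors $x'$. So it fails for at most $k$ values of $j$. Hence some $j\le Ck/\eta$ satisfies (i) and (ii).

Now take an increasing sequence of values of $T_0$, each larger than all the numbers $L'(\delta_j)$ attached to the previous one. The corresponding sets in (iii) are disjoint, and they lie in a set of volume at most $C(q)n$. So one of the first $C(q)$ values satisfies (iii). This proves the claim. As the list is finite, one $\ell$ serves for all its entries.

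Choose $T\in[T_1-q,T_1]$ so that at most $Cn/q$ triangles of $\partial Y$ meet the level set $\{d(\cdot,Q)=T\}$.

\emph{Step 2: far from $Q$.} Let $E$ be the set of points of $Y\cap(\wt S/H)$ at distance at least $T$ from $Q$, and let $d_E$ be the distance to $E$. We claim that $\{d_E\le2q\}\cap Y$ has volume at most $Cn$.

Let $z\in Y_U$ lie over this set, and suppose its image in $M_G$ is outside the sets in (i) and (iii). Then $r(z)\le T_0$. The points $x,x'$ realizing $r(z)$ are joined in $\wt S$ by a path that stays within $2T_0+c$ of $z$, so they lie in a single lift $U'$. Thus $z\in Y^+_{U'}$ and $d(z,U')\le T_0+c<d(z,U)$. It follows that $|F(z)|\ge2$. The claim now follows from (i), (iii) and Lemma \ref{lemma-hull}(2).

By averaging, choose $j\in[0,q]$ such that at most $Cn/q$ triangles meet $\{d_E=j\}$, and the shell $\{|d_E-j|\le c'+5\}\cap Y$ has volume at most $Cn/q$. Let $X'$ be the union of the triangles that meet $\{d_E\le j\}$. It has at most $Cn/q$ boundary edges. We show that its genus is also at most $Cn/q$.

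Cover $Y$ by $O_1=\{d_E<j+c'+1\}\supset X'$ and $O_2=\{d_E>j+c'\}\supset Q$, and use rational homology. The map $H_1(O_2)\to H_1(Y)$ is onto. By Mayer--Vietoris, the image of $H_1(O_1)$ in $H_1(Y)=H_1(\Ho/H)$ therefore lies in the image of $H_1(O_1\cap O_2)$. Since $Y_U$ is a union of unit balls, the volume bound puts $O_1\cap O_2$ in a subcomplex of $\Ho/H$ with $Cn/q$ simplices. So $H_1(X')\to H_1(Y)$ has rank at most $Cn/q$. Its kernel is isotropic for the intersection form of $\partial Y$, so its rank is at least the genus of $X'$.

\emph{Step 3: near $Q$.} Remove from $\partial Y$ the subsurface $X'$, the triangles in (ii), and the triangles that meet $\{d(\cdot,Q)=T\}$. Call the rest $X_1$. It has at most $Cn/q$ boundary edges, and its complement has genus at most $Cn/q$. We claim that every loop in $X_1$ is homotopic, in the complement of $Q$ in $\Ho/H$, into one side of $Q$.

A component of $X_1$ at distance more than $T$ from $Q$ misses $\wt S/H$. For it the claim holds because $\Ho/H=(\wt S/H)\times\R$ and $\wt S/H$ deformation retracts to $Q$.

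For any other component, join each lifted vertex, equivariantly, to a nearest point of $U$. An edge then extends to a path that meets $U$ only at its ends $x,x'$, with $d(x,x')\le2T+c'$. Because the nearby vertices are good, $d_S(x,x')\le R+2$, and the open ball $O$ of radius $5R$ about $x$ misses $\partial U$. By the convex hull property of minimal surfaces, the components of $U\cap O$ are properly embedded discs. The points $x,x'$ lie on the same disc, and our path lies in $O$. Each disc separates $O$, and the components of $O\setminus U$ are simply connected. So the path leaves and returns on the same side of $U$, and it can be pushed into that side. This proves the claim.

\emph{Step 4.} Consider the components with $\chi(Q)<0$. The complement of $Q$ in $\Ho/H$ is the product of $\R$ with the double $Q^+\cup Q^-$ of $Q$. The complement of $Y$ is $\partial Y\times\R$. Both are product neighborhoods of the same end, so $\partial Y$ is homotopic in the complement of $Q$ to a homeomorphism onto $Q^+\cup Q^-$. By Step 3, every loop in $X_1$ has zero geometric intersection with $\partial Q^+$. After an isotopy, $X_1$ therefore misses $\partial Q^+$.

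Removing a subsurface of genus $h$ with $b$ boundary curves lowers the genus by at most $h+b$. We may assume $\delta\le1/q$. Then $X_2=X_1\cap Q^+$ has genus at least $g-Cn/q$.

It remains to pass to the standard triangulation of $\Omega(H)/H$. By (\ref{busemann}), the projections of $\xi$ and of $\pi_{Y_U}(\xi)$ to the convex hull of $\Lambda(H)$ are within $C$ of each other. So each triangle of $\partial Y$ meets at most $C$ standard triangles of $\Omega(H)/H$. There are thus at most $Cn$ of the latter, and at most $Cn/q$ of them meet $\partial X_2$. Take the union of those in the interior of $X_2$, fill in the discs bounded by its boundary curves, and discard discs and annuli. The result $X$ lies in $\bigcup Q^+\cong\bigcup Q\subset S$. For $q\ge C/\epsilon$ it satisfies Lemma \ref{lemma-room}. \qed

\section{The lower bound}

\subsection{Mixing tame pieces}

\begin{proposition}\label{prop-mix}
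For every $K$ there is $T$ with the following property. Let $\Pc$ be a non-empty finite set of $K$-tame pieces with $-\chi=n\ge2$ and $m\le n$ joints. Then some piece of $\Pc$, with $m_\sigma$ joints of each kind $\sigma$, satisfies the following. For every $k\ge1$ there is a finite set $\Pc_k$ of pieces with $-\chi=kn$ and $km_\sigma$ joints of each kind $\sigma$, such that
$$
w(\Pc_k)\ge\big(n^{-T}w(\Pc)\big)^kk^{kn}.
$$
\end{proposition}

\begin{proof}
In this proof, bounded means bounded in terms of $K$. We include in each pattern the type of the link that follows each of its joints.

\emph{Step 1: from pieces to graphs.} Let $A$ be $K$-tame, and let $U,V$ belong to one component. By tameness, the joints and links that meet $P_v$ are visible in the $K$-pattern at $v$. So we can cellulate locally as in Section 2.3, now including their boundaries in the 1-skeleton. Then $U$ is a union of faces. Whether a face owned by $v$ lies in $U$ is decided locally: it does exactly when it can be joined to $vJ$ through nearby cells without crossing the outer side of a chain.

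By Lemma \ref{lemma-cells}, adjacent faces have owners at bounded distance. Conversely, any $u,v\in V$ are joined in $V$ by at most $d(u,v)+1$ steps of size at most $2K+1$. By tameness each step is realized by a bounded path of faces. So the owner map is a quasi-isometric embedding with bounded constants. Also, each face is at bounded distance from the joint of its owner, and hence from $\partial U$.

For each interior vertex choose locally an edge leading closer to $\partial A$. These edges form a forest of bounded depth. Let $\Gc(A)$ be the graph dual to the other interior edges. It is a spine of $A$ with at most $C(K)m$ vertices. The two sides of a forest edge are joined by a bounded path in its universal cover, which goes around the subtree beyond that edge. So the owner map is also a quasi-isometric embedding of this tree, with bounded constants.

Label a face $f$ with owner $v$ by $v^{-1}f$ and the $r$-pattern at $v$, and label its half-edges by the sides of $v^{-1}f$. Here $r=r(K)$ is large enough that the label determines all the above choices around $f$. There are finitely many labels.

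\emph{Step 2: from graphs to pieces.} Let $\Gc'$ be a finite labelled graph such that every ball of radius $\rho$ in its universal cover occurs in the universal cover of some $\Gc(A)$, with $A$ $K$-tame. We call the latter ball a model. We claim that if $\rho=\rho(K)$ is large, then $\Gc'$ defines a piece $A'$ from which it can be canonically recovered.

Glue faces along the edges of $\Gc'$, using the elements of $\Gamma$ given by the labels. Then glue the forest sides as in the models. Vertex stars, subtrees of the forest, joints and links all have bounded diameter. So we obtain a $\Gamma$-surface $A'$ with spine $\Gc'$ and a collar of chains.

Consider the universal cover of one component, and let $V'$ be the set of charts of its joints. By (K5), the owner map on its tree is a quasi-isometric embedding, with constants independent of $\rho$ once $\rho$ is large. Thus $V'$ is $K'$-quasiconvex with $K'=K'(K)$, and elements of $V'$ at bounded distance come from joints at bounded distance in the tree. After enlarging $\rho$, the patterns of $V'$ of radius $\max(r,2K'+4)$ therefore agree with those of the models. By Lemma \ref{lemma-cells}, so do the cells.

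Each face now develops into the cell of its owner, which misses the limit set. If the images of two faces meet, their owners are within $2K'+4$. The faces then lie in one model, where the developing map is injective. So $A'$ is univalent, and it is a piece. The local rules of Step 1, applied to $A'$, return $\Gc'$. This proves the claim. In particular, $\Gc'\mapsto A'$ is injective on isomorphism classes and preserves automorphism groups.

\emph{Step 3: counting.} The \emph{color} of a vertex is the labelled $\rho$-ball about it in the universal cover. The color of an oriented edge is the union of the $(\rho-1)$-balls about its ends. No edge has the same color as its reverse. Otherwise an element of $\Gamma$ with trivial square would exchange two distinct faces.

There are at most $n^{C(K)}$ possible vectors $x=(x_t)$ of numbers of vertices of each color. Choose one that carries at least the fraction $n^{-C(K)}$ of $w(\Pc)$. It determines linearly the numbers $m_\sigma$ and the numbers $y_e$ of edges of each unoriented color. We have $\sum y_e-\sum x_t=n$.

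Take $kx_t$ numbered vertices assigned the color $t$, for each $t$. For each $e$ there are $ky_e$ half-edges on each of the two sides of $e$. Match them arbitrarily. By induction on $i\le\rho$, the $i$-ball about each vertex in the universal cover is the one prescribed by its assigned color. Every graph with vector $kx$ arises in this way. So these graphs have total weight
$$
W(kx)=\prod_e(ky_e)!\Big/\prod_t(kx_t)!.
$$
By Step 2 they give a set $\Pc_k$ of this weight, and $W(x)\ge n^{-C(K)}w(\Pc)$. For $y\ge1$ we have $k^{ky}(3y)^{-k}\le(ky)!/(y!)^k\le k^{ky}$. Hence $W(kx)\ge(n^{-C(K)}W(x))^kk^{kn}$.
\end{proof}

\subsection{Closed surfaces containing a given annulus}

\begin{lemma}\label{lemma-cap}
Let $1\ne a\in\Gamma$, and let $D'$ be a closed annulus with holonomy $a$ embedded in the torus $\Omega(\langle a\rangle)/\langle a\rangle$. Then $D'$ embeds as a non-separating annulus in a closed connected univalent surface of genus at least $4$.
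\end{lemma}

\begin{proof}
Let $\wt D'\subset S^2$ be the preimage of $D'$. Call a finitely generated subgroup $H$ \emph{admissible} if $a\in H$ and $\wt D'\subset\Omega(H)$. Such a group is convex cocompact by (K2).

We first show that any two admissible groups $H_1,H_2$ have finite index subgroups that together generate an admissible group. Put $I=H_1\cap H_2$. Let $Z\subset\Omega(H_1)\cap\Omega(H_2)$ be a compact neighborhood of a fundamental domain for $a$ in $\wt D'$. By (K2), the open sets $\Omega(H_i)/I$ cover the compact surface $\Omega(I)/I$. So there are compact sets $Z\subset Z_i\subset\Omega(H_i)$ with $IZ_1\cup IZ_2=\Omega(I)$.

Only finitely many $h\in H_i$ have $hZ_i\cap Z_i\neq\emptyset$. By (K3), some finite index subgroup $I<H_i'<H_i$ omits those that are not in $I$. Every $h\in H_i'\setminus I$ then maps $IZ_i$ into $IZ_{3-i}\setminus IZ_i$. So an alternating product of such elements moves $Z$ off itself. Hence $\inte Z\subset\Omega(\langle H_1',H_2'\rangle)$, as required.

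Next, take an $a$-invariant line in the strip $\Omega(\langle a\rangle)\setminus\wt D'$. By (K1), we can cover it by the $a$-translates of finitely many small Jordan domains that meet it, bounded by limit sets of quasifuchsian groups $G_1,\dots,G_r$. We may assume that none of these domains contains another. Then intersecting domains have intersecting boundaries, so $\Xi=\bigcup_{i,j}a^i\Lambda(G_j)$ is connected.

We take the domains so small that $\Lambda(G_j)$ lies in an open disc $O_j$ whose closure lies in the strip and has disjoint $a$-translates. By (K3), $G_j$ has a finite index subgroup $G_j'$ whose non-trivial elements map $S^2\setminus O_j$ into $O_j$. Every element of $\langle a,G_j'\rangle\setminus\langle a\rangle$ maps the complement of $\bigcup_ia^iO_j$ into this union. So $\langle a,G_j'\rangle$ is admissible.

Combining these groups one at a time, we get an admissible group containing a finite index subgroup of each $G_j$. Let $H$ be generated by these subgroups and $a$. It is admissible. Each generator maps $\Xi$ to a set that meets $\Xi$, so $\Lambda(H)=\overline{H\Xi}$ is connected. Therefore the component of $\Omega(H)$ containing $\wt D'$ is simply connected. Its quotient by its stabilizer, which contains $a$, is a closed univalent surface of genus at least $2$.

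By (K3), $D'$ embeds in a finite cover of this surface. It lifts to a non-separating annulus in a suitable double cover. A second double cover makes the genus at least $4$.
\end{proof}

\subsection{Amalgamating pieces}
The constants in the next proposition do not depend on any tameness constant.

\begin{proposition}\label{prop-close}
Suppose that some piece has $-\chi=n$ and $m_\sigma$ joints of each kind $\sigma$, where $0<m=\sum m_\sigma\le n/C$. Then there is an integer $N_1$ with $|N_1-n|\le Cm$ and the following property. Let $k$ be even, let $N=kN_1$, and let $\Pc_k$ be a finite set of pieces with $-\chi=kn$ and $km_\sigma$ joints of each kind $\sigma$. Then there are at least
$$
w(\Pc_k)\,N^{N-kn}\Big(\frac{m}{Cn}\Big)^{Ckm}
$$
closed connected univalent surfaces with $-\chi=N$ whose limit set has a translate meeting both $J$ and $\gamma_0J$.
\end{proposition}

\begin{proof}
Put $\mu=km$. We enlarge $A\in\Pc_k$ in three stages. We check that a stage that lowers $\chi$ by $t$ has $|t|\le C\mu$ and multiplies the weight by at least $C^{-\mu}\mu^t$. For this we use that $C^{-\mu}\mu^j\le j!\le C^\mu\mu^j$ when $j$ is at most a constant times $\mu$.

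\emph{Stage 1: balancing the joints.} Each piece has a vector that records its numbers of joints of each kind. These vectors generate a finitely generated abelian group. Fix, once for $\M$, connected pieces $B_1,\dots,B_r$ whose vectors ${\bf b}_i$ generate this group. Write $(m_\sigma)=\sum(p_i-q_i){\bf b}_i$ with integers $0\le p_i,q_i\le Cm$.

Let $A_1$ be the disjoint union of $A$ and a degree $kq_i$ cover of each $B_i$. Let each of $A_2,A_3,A_4$ be a disjoint union of degree $kp_i$ covers of the $B_i$. The covers are arbitrary and need not be connected. The four pieces $A_j$ have the same even number $m'_\sigma\le C\mu$ of joints of each kind, and they have even Euler characteristics. The degree $p$ covers of $B_i$ have total weight $(p!)^{-\chi(B_i)}$, which gives the required factor.

\emph{Stage 2: connecting the joints.} Fix $\lambda\in\Gamma$ with $\lambda(S^2\setminus\inte J)\subset\inte J$. Then $J\cap\lambda J$ is an annulus. Fix disjoint bands $R_\pm$ across it, joining $e_\pm$ to $\lambda e_\pm$. Of the two remaining rectangles, one joins the left side of $J$ to the right side of $\lambda J$. The other joins the right side of $J$ to the left side of $\lambda J$.

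Match the joints of $A_1$ with those of $A_2^*$, preserving kinds. From each joint of $A_1$ remove the remaining rectangle that touches $\partial A_1$. The disc $J\setminus\inte\lambda J$ becomes a flap. It is complementary to the matched joint of $A_2^*$, placed in the position $\lambda J$. Lemma \ref{lemma-glue} gives a univalent surface $W^+$. In the same way, a matching between $A_3^*$ and $A_4$ gives a univalent surface $W^-$. Each matching lowers $\chi$ by $m'=\sum m'_\sigma$.

The links and the copies of $R_\pm$ form a collar of $\partial W^\pm$. Start at a link of type $\tau$ in $A_1$ or $A_3^*$, and write $\gamma=\gamma_\tau$. Since kinds are preserved, the collar develops successively to
$$
L_\tau,\quad\gamma R_-,\quad\gamma\lambda\gamma^{-1}L_\tau,\quad a_\tau R_+,\quad a_\tau L_\tau,\ \dots,\qquad\text{where }a_\tau=\gamma\lambda\gamma^{-1}\lambda^{-1}.
$$
The element $a_\tau$ maps $S^2\setminus\inte J$ into $\gamma J$. So it has one fixed point in $J$ and one in $\gamma J$, and the annulus between $\partial J$ and $a_\tau\partial J$ is a fundamental domain for it. The first four rectangles form a band across this annulus. They project to an embedded annulus $D_\tau$ in the torus $\Omega(\langle a_\tau\rangle)/\langle a_\tau\rangle$, which depends only on $\tau$.

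Let $j_\tau$ be the number of links of type $\tau$ in $A_1$; we ignore types with $j_\tau=0$. The collar of $\partial W^\pm$ is the union over $\tau$ of degree $j_\tau$ covers of $D_\tau$. The rest of $W^+$ is attached on the left of $D_\tau$, and the rest of $W^-$ on the right.

We keep only the matchings for which all these covers have even monodromy. For $\tau\neq\tau_0$, composing a matching with a transposition of two joints of kind $(\tau_0,\tau)$ changes the signs for $\tau$ and $\tau_0$, and no others. If $W^+$ has $b$ boundary curves, the product of all the signs is
$$
(-1)^{m'-b}=(-1)^{m'+\chi(W^+)}=(-1)^{\chi(A_1)+\chi(A_2)}=1,
$$
and likewise for $W^-$. So for each of $W^\pm$ we keep at least $2^{-|\Lc|}\prod m'_\sigma!$ matchings, which gives the required factor.

\emph{Stage 3: capping.} Let $D'_\tau$ be the closure of the complement of $D_\tau$ in its torus. Apply Lemma \ref{lemma-cap} to it, once for each $\tau\in\Lc$, and remove its interior. This gives a connected surface $E_\tau$ of genus $h_\tau\ge3$ whose boundary consists of the two sides of $D_\tau$. Glue to $W^+\sqcup W^-$ a connected cover of $E_\tau$ of degree $j=j_\tau$ that extends the given covers of these two curves.

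The result $F$ is closed. It is univalent by Lemma \ref{lemma-glue}. Indeed, $E_\tau$ with a copy of $D'_\tau$ attached to each boundary curve is univalent, and so are its covers. The resulting flaps are complementary to the collars of $W^\pm$. The surface $F$ is connected because every component of every $A_i$ has a link of type $\tau_0$.

To specify the cover of $E_\tau$, identify the two sets of sheets along an arc, in one of $j!$ ways. Then choose $2h_\tau$ permutations whose product of commutators is a prescribed even permutation. Take the first to be a $j$-cycle, and take the next $2h_\tau-5$ arbitrarily. By the Frobenius formula, the last four can be chosen in
$$
(j!)^3\sum_\psi\frac{\psi(\alpha)}{\psi(1)^3}\ge\frac{(j!)^3}{C}
$$
ways. Here $\alpha$ is an even permutation and $\psi$ runs over the irreducible characters of the symmetric group. The inequality holds for large $j$ because the two linear characters contribute $2$ and $\sum\psi(1)^{-2}\to2$ \cite{mp}. It holds for bounded $j$ because every even permutation is a commutator \cite{ore}. So there are at least $(j!)^{2h_\tau}/(Cj)$ choices, while $\chi$ drops by $2h_\tau j$. This is the required factor.

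Every change in $\chi$ is linear in $k$, so $-\chi(F)=N=kN_1$ with $|N_1-n|\le Cm$. We have built at least $w(\Pc_k)C^{-\mu}\mu^{N-kn}$ isomorphism classes of surfaces $F=\Omega/G$ together with their decompositions. The group $G$ contains a conjugate of a power of $a_{\tau_0}$, so its limit set has the stated property.

\emph{Forgetting the decomposition.} Each of the $2m'$ joints of $A_1$ and $A_3^*$ gives a chart $v$, and hence a coset $Gv$. Record with it the kind of the joint and which of $W^\pm$ it belongs to. Record also which joints of the $B_i$, if any, it and its partner cover. There are at most $C$ possible records for each coset.

These data locate in $F$ the rectangles kept in Stage 2 and the boundaries of the caps. So they determine the pieces and the matchings. They also determine the covering maps, since a map of connected $\Gamma$-surfaces is determined by one germ. Thus they determine the decomposition.

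The point $vo$ is within $C$ of the axis of some $va_\tau v^{-1}$, which lies in the convex hull of $\Lambda(G)$. It is also within $C$ of the complement of the hull, because $\Omega$ contains the $v$-image of one of two fixed rectangles. So it is within $C$ of the boundary of the hull. Modulo $G$, this boundary consists of pleated surfaces of total area at most $4\pi N$ and systole at least $1/C$. Hence at most $CN$ cosets are available. Since $\mu\le m'\le C\mu$, the surface $F$ has at most
$$
\binom{CN}{2m'}\le\Big(\frac{Cn}{m}\Big)^{C\mu}
$$
decompositions. Finally, $\mu^{N-kn}\ge N^{N-kn}(m/(Cn))^{C\mu}$. The proposition follows.
\end{proof}

\subsection{The proof of Theorem \ref{thm-main}}\label{sec-end}
We first choose the integer $n_0$ of Section \ref{sec-pieces}. Call a closed univalent surface $\Omega/G$ \emph{maximal} if $G$ is the full stabilizer of $\Omega$ in $\Gamma$. Each $\Omega/G$ finitely covers a maximal surface with the same limit set. Commensurable groups have the same limit set, so each class counted by $s_1$ gives at most two maximal surfaces.

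By (\ref{km}), there are at most $(C\nu)^\nu$ closed connected univalent surfaces with $-\chi=\nu>0$. By the Frobenius formula, each has at most $d\,2^d(d!)^\nu$ connected covers of degree $d$. So the number of non-maximal surfaces with $-\chi=N$ that cover a maximal one with $-\chi\ge n_0$ is at most
$$
\sum_{n_0\le\nu\le N/2}(C\nu)^{N/2}\,4^N(N/\nu)^N\le\big(CN/\sqrt{n_0}\big)^N.
$$
Here $C$ comes from (\ref{km}) alone. We fix $n_0$ so that this is at most $(\cc N/2)^N$.

Let $\delta>0$ be small. Take $K$ from Theorem \ref{thm-upper} and $T$ from Proposition \ref{prop-mix}. Choose $n$, large in terms of $\delta$ and $T$, with $\wt s(n)\ge(e^{-\delta}\cc n)^n$. Theorem \ref{thm-upper} gives a set $\Pc$ of $K$-tame pieces, with $-\chi=n'\ge(1-\delta)n$ and $m\le\delta n$ joints, such that
$$
(n')^{-T}w(\Pc)\ge(e^{-C\delta}\cc\,n')^{n'}.
$$
By Proposition \ref{prop-mix},
$$
w(\Pc_k)\ge(e^{-C\delta}\cc\,kn')^{kn'}\qquad\text{for every }k\ge1.
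$$
Proposition \ref{prop-close} now gives $N_1$ with $|N_1-n'|\le C\delta n'$ and, for every even $k$, at least
\begin{equation}\label{final}
\big(e^{-C\delta\log(1/\delta)}\,\cc\,N\big)^N
\end{equation}
closed connected univalent surfaces with $-\chi=N=kN_1$.

By the choice of $J$ and $\gamma_0$, none of these surfaces covers one with $-\chi<n_0$. By the choice of $n_0$, all but $(\cc N/2)^N$ of them are therefore maximal. For $\delta$ small and $k$ large, the number of commensurability classes of quasifuchsian groups that they represent is thus at least a quarter of (\ref{final}).

Given a large $g$, take the largest even $k$ with $kN_1\le2g-2$. Then $2g-N$ is bounded independently of $g$, so
$$
\liminf_{g\to\infty}\frac1g\sqrt[2g]{s_1(\M,g)}\ge2\cc\,e^{-C\delta\log(1/\delta)}.
$$
This holds even if only quasifuchsian subgroups are counted. As $C$ does not depend on $\delta$, the lower limit is at least $2\cc$. On the other hand $s_2(\M,g)=\sum_{n\le2g-2}\wt s(n)$, so the definition of $\cc$ gives
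$$
\limsup_{g\to\infty}\frac1g\sqrt[2g]{s_2(\M,g)}\le2\cc.
$$
Since $s_1\le s_2$, Theorem \ref{thm-main} holds with $c(\M)=2\cc$. \qed

\begin{thebibliography}{99}

\bibitem{agol-1} I. Agol, \emph{Tameness of hyperbolic 3-manifolds}, arXiv:math/0405568.
\bibitem{agol-2} I. Agol, \emph{The virtual Haken conjecture} (with an appendix by I. Agol, D. Groves and J. Manning), Doc. Math. 18 (2013).
\bibitem{baker-cooper} M. Baker, D. Cooper, \emph{A combination theorem for convex hyperbolic manifolds, with applications to surfaces in 3-manifolds}, J. Topol. 1 (2008).
\bibitem{bonahon} F. Bonahon, \emph{Bouts des vari\'et\'es hyperboliques de dimension 3}, Ann. of Math. 124 (1986).
\bibitem{bc} C. Bordenave, P. Caputo, \emph{Large deviations of empirical neighborhood distribution in sparse random graphs}, Probab. Theory Related Fields 163 (2015).
\bibitem{bowen} L. Bowen, \emph{The ergodic theory of free group actions: entropy and the $f$-invariant}, Groups Geom. Dyn. 4 (2010).
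\bibitem{bz} Yu. Burago, V. Zalgaller, \emph{Geometric inequalities}, Springer, 1988.
\bibitem{cg} D. Calegari, D. Gabai, \emph{Shrinkwrapping and the taming of hyperbolic 3-manifolds}, J. Amer. Math. Soc. 19 (2006).
\bibitem{cmn} D. Calegari, F. Marques, A. Neves, \emph{Counting minimal surfaces in negatively curved 3-manifolds}, Duke Math. J. 171 (2022).
\bibitem{canary} R. Canary, \emph{A covering theorem for hyperbolic 3-manifolds and its applications}, Topology 35 (1996).
\bibitem{cf} D. Cooper, D. Futer, \emph{Ubiquitous quasi-Fuchsian surfaces in cusped hyperbolic 3-manifolds}, Geom. Topol. 23 (2019).
\bibitem{cdp} M. Coornaert, T. Delzant, A. Papadopoulos, \emph{G\'eom\'etrie et th\'eorie des groupes}, Lecture Notes in Math. 1441, Springer, 1990.
\bibitem{fhs} M. Freedman, J. Hass, P. Scott, \emph{Least area incompressible surfaces in 3-manifolds}, Invent. Math. 71 (1983).
\bibitem{gitik} R. Gitik, \emph{Ping-pong on negatively curved groups}, J. Algebra 217 (1999).
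\bibitem{hrw} X. H. Han, Z. Rao, J. Wan, \emph{Counting surface subgroups in cusped hyperbolic 3-manifolds}, arXiv:2602.20098.
\bibitem{hempel} J. Hempel, \emph{3-manifolds}, Ann. of Math. Studies 86, 1976.
\bibitem{km-1} J. Kahn, V. Markovi\'c, \emph{Immersing almost geodesic surfaces in a closed hyperbolic three manifold}, Ann. of Math. 175 (2012).
\bibitem{km-2} J. Kahn, V. Markovi\'c, \emph{Counting essential surfaces in a closed hyperbolic three-manifold}, Geom. Topol. 16 (2012).
\bibitem{kms} J. Kahn, V. Markovi\'c, I. Smilga, \emph{Geometrically and topologically random surfaces in a closed hyperbolic three manifold}, arXiv:2309.02847.
\bibitem{kw} J. Kahn, A. Wright, \emph{Nearly Fuchsian surface subgroups of finite covolume Kleinian groups}, Duke Math. J. 170 (2021).
\bibitem{maskit} B. Maskit, \emph{Kleinian groups}, Springer, 1988.
\bibitem{masters} J. Masters, \emph{Counting immersed surfaces in hyperbolic 3-manifolds}, Algebr. Geom. Topol. 5 (2005).
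\bibitem{mp} T. M\"uller, J.-C. Puchta, \emph{Character theory of symmetric groups and subgroup growth of surface groups}, J. London Math. Soc. 66 (2002).
\bibitem{ore} O. Ore, \emph{Some remarks on commutators}, Proc. Amer. Math. Soc. 2 (1951).
\bibitem{schoen} R. Schoen, \emph{Estimates for stable minimal surfaces in three dimensional manifolds}, Ann. of Math. Studies 103, 1983.
\bibitem{sy} R. Schoen, S.-T. Yau, \emph{Existence of incompressible minimal surfaces and the topology of three dimensional manifolds with non-negative scalar curvature}, Ann. of Math. 110 (1979).
\bibitem{ss} P. Susskind, G. Swarup, \emph{Limit sets of geometrically finite hyperbolic groups}, Amer. J. Math. 114 (1992).
\bibitem{thurston} W. Thurston, \emph{The geometry and topology of three-manifolds}, Princeton lecture notes, 1979.

\end{thebibliography}

\end{document}
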